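# Generalized Serre–Tate Ordinary Theory for All Reductive Groups and All Levels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Serre–Tate theory of $\mu$-ordinary points from hyperspecial level to every reductive group over $\mathbf Q_p$, every prime $p$, and every level. Each deformation space is a formal polydisc, obtained as a quotient of a unipotent formal group. At parahoric level it has a canonical lift and is a tower of torsors under formal $p$-divisible groups. It carries an equivariant formal Lie group structure if and only if the unipotent group is commutative. Its torsion points are the points with complex multiplication, and they satisfy equidistribution, Manin–Mumford, and Tate–Voloch theorems. For quasi-split groups, the polydisc property characterizes ordinariness.

**Key words:** $p$-divisible groups, ordinariness, canonical lifts, formal Lie groups, Shimura varieties, parahoric subgroups, complex multiplication.

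**MSC 2020:** 11G15, 11G18, 14G35, 14L05.

## 1. Introduction

Let $p$ be any prime, $k=\overline{\mathbf F}_p$, and $L=W(k)[1/p]$. Let $C$ be a completed algebraic closure of $L$. For a finite extension $E$ of $\mathbf Q_p$ in $C$, put $\breve E=EL$.

Serre and Tate showed that the deformation space of an ordinary abelian variety over $k$ is a formal torus. Its origin is the canonical lift, and its torsion points are the CM lifts. Vasiu [Va] generalized this theory to abelian varieties with crystalline Hodge cycles that define a reductive group scheme. For Shimura varieties, this means that the group is unramified at $p$ and that the level is hyperspecial. We remove both conditions. Our local results also need no symplectic embedding.

**1.1. Local Shimura data.** Let $G$ be a connected reductive group over $\mathbf Q_p$, let $\mu$ be a conjugacy class of minuscule cocharacters defined over $E$, and let $b\in G(L)$. We normalize signs so that $[b]\in B(G,\mu)$. Let $\nu$ be the Newton cocharacter of $b$ and $J_b$ its $\sigma$-centralizer. We call $b$ *$\mu$-ordinary* if the dominant conjugate of $\nu$ equals the Galois average $\mu^\diamond$ of $\mu$.

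For a compact open subgroup $K\subset G(\mathbf Q_p)$, let $\mathcal M_K$ be the local Shimura variety over $\breve E$ [SW2, Lecture 24]. A classical point $y$ of $\mathcal M_K$ has a crystalline Galois representation $\rho_y$ with values in $G(\mathbf Q_p)$.

**1.2. Serre–Tate pairs.** Let $T_E=\operatorname{Res}_{E/\mathbf Q_p}\mathbf G_m$, and let $\delta:\mathbf G_m\to T_E$ be the diagonal. The group $\operatorname{Gal}_{\breve E}$ acts on every representation of $T_E$ through the Lubin–Tate character $\chi:\operatorname{Gal}_{\breve E}\twoheadrightarrow O_E^\times$. We call a representation of $T_E$ *formal* if each of its weights is $\prod_{\tau\in\Sigma}\tau$ for a non-empty set $\Sigma$ of embeddings of $E$.

Let $F/\breve E$ be finite. A *Serre–Tate pair* $(U,\Gamma)$ over $F$ consists of:

- a unipotent group $U$ over $\mathbf Q_p$, with an action of $T_E$ for which $\mathfrak u=\operatorname{Lie}U$ is formal;
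- a $\operatorname{Gal}_F$-stable compact open subgroup $\Gamma\subset U(\mathbf Q_p)$.

In Section 3 we construct a formal group $\widetilde U$ over $O_F$ and a flat subgroup $\overline\Gamma$. We prove that
$$D(U,\Gamma):=\widetilde U/\overline\Gamma\ \simeq\ \operatorname{Spf}O_F[[t_1,\dots,t_d]].$$
The points in $U(\mathbf Q_p)/\Gamma\subset D(U,\Gamma)(O_C)$ are its *torsion points*. If $U$ is commutative, then $D(U,\Gamma)$ is the formal $p$-divisible group with Tate module $\Gamma$. A subscript $\eta$ denotes the generic fibre.

**1.3. Basic Theorem A.** *Assume that $b$ is $\mu$-ordinary. After a finite unramified extension of $E$, there is a homomorphism $r:T_E\to G$ with the following properties. Here $U\subset G$ is the unipotent subgroup whose Lie algebra is the sum of the positive weight spaces of $r\circ\delta$.*

**(a)** *For every $K$ there are a finite abelian extension $F/\breve E$ and representatives $g$ of $U(\mathbf Q_p)\backslash G(\mathbf Q_p)/K$ such that, with $\Gamma_g=U(\mathbf Q_p)\cap gKg^{-1}$, each $(U,\Gamma_g)$ is a Serre–Tate pair over $F$ and*
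$$\mathcal M_{K,F}\simeq\coprod_g D(U,\Gamma_g)_\eta .$$

**(b)** *A classical point $y$ is a torsion point if and only if $\rho_y$ maps an open subgroup into a torus.*

**(c)** *If $K$ is parahoric, one can take $F=\breve E$. Each component then has a canonical $\breve E$-rational torsion point, its canonical lift, which is fixed by the stabilizer of the component in $J_b(\mathbf Q_p)$. With this point as origin there is a tower*
$$D(U,\Gamma_g)=D_n\to\cdots\to D_1\to\operatorname{Spf}O_{\breve E}$$
*in which each arrow is a torsor under an isoclinic formal $p$-divisible group over $O_{\breve E}$.*

**1.4. The geometric context.** Let $(\mathbf G,X)$ be a Shimura datum whose connected centre has the same split rank over $\mathbf Q$ and $\mathbf R$. Let $G=\mathbf G_{\mathbf Q_p}$, and let $K_0\subset G(\mathbf Q_p)$ be parahoric. Let $\mathcal S$ over $O_{\breve E}$ be a canonical integral model of level $K_0K^p$ in the sense of Pappas–Rapoport [PR], with $K^p$ small. Such models exist for all data of Hodge type [PR], [DHKZ].

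**Basic Theorem B.** *Let $x\in\mathcal S(k)$ be $\mu$-ordinary.*

**(a)** *The formal completion of $\mathcal S$ at $x$ is one of the towers of 1.3 (c).*

**(b)** *Let $K\subset K_0$ be any open subgroup, and let $F$ be as in 1.3 (a). Let $\mathcal S'$ be the normalization of $\mathcal S$ in $\operatorname{Sh}_{KK^p}\otimes F$. The formal completion of $\mathcal S'$ at any point above $x$ is some $D(U,\Gamma_g)$. In particular, $\mathcal S'$ is smooth over $O_F$ at every $\mu$-ordinary point.*

**(c)** *If $(\mathbf G,X)$ is of Hodge type, the torsion points of these completions are exactly the lifts whose abelian variety has complex multiplication.*

**1.5. Formal Lie groups.** An open subgroup of $\delta(\mathbf Z_p^\times)$ acts on $D(U,\Gamma)$. In Theorem A it acts through $J_b(\mathbf Q_p)$, so any functorial group law must be invariant under it.

**Basic Theorem C.** *For a Serre–Tate pair $(U,\Gamma)$, the following are equivalent.*

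**(i)** *$U$ is commutative.*

**(ii)** *$D(U,\Gamma)$ has a formal Lie group structure invariant under an open subgroup of $\delta(\mathbf Z_p^\times)$.*

**(iii)** *The special fibre $D(U,\Gamma)_k$ has a multiplication with two-sided unit, not assumed associative, that is invariant under such a subgroup.*

For example, take a Picard modular surface at an inert or ramified prime, with $p=2$ allowed. Then $U$ is a Heisenberg group. At parahoric level the deformation space is a $\widehat{\mathbf G}_m$-torsor over a Lubin–Tate group of height two. It has no functorial group law, not even a non-commutative one.

**1.6. Torsion points.** A $T_E$-stable subgroup $H\subset U$ and an element $u\in U(\mathbf Q_p)$ define, over a finite extension of $F$, a finite morphism
$$D(H,H(\mathbf Q_p)\cap u\Gamma u^{-1})\to D(U,\Gamma),\qquad h\mapsto hu .$$
We call it a *linear subspace*, and we call it *proper* if $H\ne U$. Write $D(U,\Gamma)=\operatorname{Spf}R$, and let $\|\cdot\|$ be the Gauss norm on $R$.

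**Basic Theorem D.**

**(a)** *Let $0\ne f\in R$ and $c<1$. The torsion points $y$ with $|f(y)|\le c\|f\|$ lie on finitely many proper linear subspaces. Thus $|f(y_n)|\to\|f\|$ for every sequence of torsion points that eventually leaves each proper linear subspace.*

**(b)** *Let $f_1,\dots,f_m\in R$. There are $\varepsilon>0$ and finitely many linear subspaces on which all $f_i$ vanish, such that every torsion point outside them satisfies $\max_i|f_i(y)|\ge\varepsilon$.*

**(c)** *An irreducible closed subset of $\operatorname{Spec}R$ in which the torsion points are dense is the image of a linear subspace.*

**1.7. Theorem (converse).** *Assume that $G$ is quasi-split. If all connected components of $\mathcal M_{K,C}$ are open polydiscs for every $K$, then $b$ is $\mu$-ordinary.*

**1.8. On literature.** At hyperspecial level, besides [Va], Moonen [Mo] introduced cascades for PEL type, and Shankar–Zhou [SZ] and Hong [Hg] treated Hodge type. Canonical lifts for exceptional types appear in [BST]. The most general earlier structure theorem known to us is that of Madapusi–Youcis [MY, Thm. 7.4.5], which gives towers and canonical lifts for all types at hyperspecial level. Beyond that level, Kisin–Zhou [KZ] constructed canonical lifts in parahoric situations of Hodge type, and Noot [No] treated points whose abelian variety is ordinary in the classical sense.

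The group $\widetilde U$ comes from Caraiani–Scholze [CS]; Howe [Ho] related it to classical Serre–Tate theory. Over $k$, quotients like $D(U,\Gamma)_k$ are the Tate-linear formal varieties of Chai–Oort [CO] and D'Addezio–van Hoften [DvH]. Section 3 carries their construction to ramified mixed characteristic and arbitrary $\Gamma$. Theorems C and D use their rigidity theorem. Formula (4) below is a form of Hodge–Newton reduction, cf. [Ha], [GI]. Serban [Se] proved results of Manin–Mumford and Tate–Voloch type for commutative formal groups. Qiu [Qi] proved a Tate–Voloch theorem for ordinary CM points and raised the $\mu$-ordinary case.

Theorem D concerns one residue polydisc at a time. We do not prove Theorem 1.7 for groups that are not quasi-split, and we do not treat the non-generic notions of ordinariness of [Va].

**1.9. On contents.** Sections 2 and 3 construct $D(U,\Gamma)$. Section 4 proves Theorem A, Section 5 proves Theorem B, Section 6 proves Theorems C and D, and Section 7 proves Theorem 1.7.

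## 2. Preliminaries

**2.1. Conventions.** Fix $F$, put $O=O_F$, and let $\pi$ be a uniformizer. We view formal schemes as fpqc sheaves on $O$-algebras in which $p$ is nilpotent. Points with values in adic rings are defined by passing to the limit. "Stable" means $\operatorname{Gal}_F$-stable. As $\chi(\operatorname{Gal}_F)$ is Zariski dense in $T_E$, a polynomial map between formal representations is Galois equivariant if and only if it is $T_E$-equivariant.

We write $\mathbf D$ for the covariant functor $D_{\rm cris}$. Thus $\mathbf D(\mathbf Q_p(1))$ has slope $-1$ and filtration jump $-1$.

A formal representation $V$ is crystalline with Hodge–Tate weights in $\{0,1\}$. Hence each stable lattice $\Lambda\subset V$ is the Tate module of a unique $p$-divisible group $X_\Lambda$ over $O$ [Ki, Cor. 2.2.6]. The part of $V$ of $\delta$-weight $i$ gives an isoclinic group of slope $i/[E:\mathbf Q_p]>0$. So $X_\Lambda$ is connected, and we regard it as a formal Lie group.

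**2.2. Universal covers.** Put $\widetilde V=\varprojlim_pX_\Lambda$, which does not depend on $\Lambda$, and $\overline\Lambda=\varprojlim X_\Lambda[p^n]$. We use the following facts from [SW1, §3, Thm. 4.1.4, §5.1].

**(i)** We have $\widetilde V\simeq\operatorname{Spf}O[[x_1^{1/p^\infty},\dots,x_d^{1/p^\infty}]]$ and $\widetilde V(A)=\widetilde V(A/\pi A)$. The map $\widetilde V\to X_\Lambda$ is a torsor under the flat affine group $\overline\Lambda$.

**(ii)** If $B$ is a quotient of a perfect $k$-algebra by a finitely generated ideal, then $\widetilde V(B)=(\mathbf D(V)\otimes_LB^+_{\rm cris}(B))^{\varphi=1}$.

**(iii)** For $p$-complete flat $O$-algebras $A$ there is a functorial quasi-logarithm $\operatorname{qlog}:\widetilde V(A)\to\mathbf D(V)\otimes_LA[1/p]$. Modulo $\operatorname{Fil}^0$ it is the logarithm of $X_\Lambda$. For perfectoid $A$ it is induced by Fontaine's map $\theta$. The inclusion $V\subset\widetilde V(O_C)$ is given by the crystalline comparison isomorphism.

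Let $\beta:V_1\times\dots\times V_m\to V$ be an equivariant multilinear map of formal representations. By (ii), $\mathbf D(\beta)$ defines a multilinear morphism of the special fibres of the universal covers. By (i), this extends uniquely to a morphism $\widetilde\beta:\prod\widetilde V_i\to\widetilde V$ over $O$. It restricts to $\beta$ on $\prod V_i$.

The construction respects sums, composition, and permutation of variables. By polarization, we obtain a product-preserving functor $f\mapsto\widetilde f$ on equivariant polynomial maps.

**2.3. Lemma.** *Given stable lattices $\Lambda_i\subset V_i$ and $\Lambda\subset V$, there is $N$ such that $p^N\widetilde\beta(\prod\overline\Lambda_i)\subset\overline\Lambda$.*

*Proof.* Let $A$ be the $p$-complete flat $O$-algebra representing $\prod\overline\Lambda_i$, and let $(x_i)$ be the universal point. We claim that
$$\operatorname{qlog}\widetilde\beta(x_1,\dots,x_m)=\mathbf D(\beta)(\operatorname{qlog}x_1,\dots,\operatorname{qlog}x_m).\tag{1}$$
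By functoriality, each side is obtained by evaluating a series with exponents in $\mathbf Z[1/p]_{\ge0}$ in the coordinates of $\prod\widetilde V_i$, convergent on the open unit polydisc. Such a series is determined by its values on $O_C$-points. On these points (1) holds because $\theta$ is a ring homomorphism.

Each $\operatorname{qlog}x_i$ lies in $\operatorname{Fil}^0$, and $\mathbf D(\beta)$ respects filtrations. So the image $z\in X_\Lambda(A)$ of $\widetilde\beta(x_1,\dots,x_m)$ satisfies $\log z=0$. For some $N$ we have $p^Nz\equiv0$ modulo $p^2A$. The logarithm is injective on such points, so $p^Nz=0$. ∎

**2.4. Closures.** Let $\Xi\subset V$ be a stable compact open subset. Choose a stable lattice $\Lambda$ with $\Xi+\Lambda=\Xi$. The finite set $\Xi/\Lambda$ of torsion points of $X_\Lambda$ has a schematic closure that is finite and flat over $O$. Let $\overline\Xi\subset\widetilde V$ be its inverse image.

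This is a flat affine $p$-adic formal scheme. It does not depend on $\Lambda$, because isogenies are flat. Its formation commutes with products, and for a lattice it agrees with 2.2.

**2.5. Proposition.** *Let $f:V\to V'$ be an equivariant polynomial map. If $f(\Xi)\subset\Xi'$, then $\widetilde f(\overline\Xi)\subset\overline{\Xi'}$.*

*Proof.* Choose stable lattices $\Lambda_1\supset\Xi$ and $\Lambda'$ with $\Xi'+\Lambda'=\Xi'$. The difference $\widetilde f(x+y)-\widetilde f(x)$ is a sum of multilinear expressions in $x$ and $y$, each involving $y$. Put $\Lambda=p^n\Lambda_1$ with $n$ large. Then $\Xi+\Lambda=\Xi$, and by Lemma 2.3 the difference lies in $\overline{\Lambda'}$ whenever $x\in\overline\Lambda_1$ and $y\in\overline\Lambda$.

Thus $\widetilde f$ induces a morphism from the finite flat scheme $\overline\Lambda_1/\overline\Lambda=X_\Lambda[p^n]$ to $X_{\Lambda'}$. It maps $\Xi/\Lambda$ into $\Xi'/\Lambda'$. It therefore maps the closure of the first set into the closure of the second. ∎

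## 3. Serre–Tate spaces

**3.1. The construction.** Let $(U,\Gamma)$ be a Serre–Tate pair. Identify $U$ with $\mathfrak u$ by the exponential. Multiplication and inversion are equivariant polynomial maps, so they make $\widetilde{\mathfrak u}$ into a group $\widetilde U$. By Proposition 2.5, $\overline\Gamma$ is a subgroup. We define $D=D(U,\Gamma)$ to be the quotient sheaf $\widetilde U/\overline\Gamma$.

Let $\mathfrak u=\bigoplus_{i=1}^n\mathfrak u_i$ be the grading by $\delta$. Put $U_{\ge i}=\exp\bigoplus_{j\ge i}\mathfrak u_j$. Let $\Lambda_i$ be the image of $\Gamma\cap U_{\ge i}$ in $U_{\ge i}/U_{\ge i+1}=\mathfrak u_i$.

We call $\Gamma$ *split* if for every $i$ there is an equivariant polynomial section $s_i:\mathfrak u_i\to U_{\ge i}$ with $s_i(\Lambda_i)\subset\Gamma$.

**3.2. Lemma.** *There is a stable graded lattice $\Lambda\subset\mathfrak u$ such that, for all large $m$, $\exp(p^m\Lambda)$ is a split normal subgroup of $\Gamma$.*

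*Proof.* Choose stable lattices $\Lambda'_j\subset\mathfrak u_j$ successively, so that $\Lambda'_j$ contains the $j$-th component of $\operatorname{Ad}(\gamma)\Lambda_i'$ for all $\gamma\in\Gamma$ and $i<j$. This is possible because $\Gamma$ is compact. Then $\Lambda=\bigoplus\Lambda'_j$ is preserved by $\operatorname{Ad}\Gamma$. For large $m$, the lattice $p^m\Lambda$ is closed under the Campbell–Hausdorff law and lies in $\log\Gamma$. Take $s_i=\exp$. ∎

**3.3. Theorem.**

**(a)** *If $\Gamma$ is split, let $D_i$ be the sheaf attached to $U/U_{\ge i+1}$ and the image of $\Gamma$. Then $D_i\to D_{i-1}$ is a torsor under $X_{\Lambda_i}$.*

**(b)** *For every $\Gamma$ we have $D\simeq\operatorname{Spf}O[[t_1,\dots,t_d]]$, where $d=\sum_i\dim X_{\Lambda_i}$.*

*Proof.* Suppose first that $\Gamma$ is split. The map $(v_i)\mapsto s_1(v_1)\cdots s_n(v_n)$ is an equivariant isomorphism of varieties $\prod\mathfrak u_i\to U$. It maps $\prod\Lambda_i$ onto $\Gamma$. Proposition 2.5, applied to this map and its inverse, identifies $\overline\Gamma$ with $\prod\overline\Lambda_i$.

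The same holds for $U'=U/U_{\ge n}$ and the image $\Gamma'$ of $\Gamma$. Hence $\widetilde U\to\widetilde U'$ and $\overline\Gamma\to\overline{\Gamma'}$ are surjective, with central kernels $\widetilde{\mathfrak u}_n$ and $\overline\Lambda_n$. So $D_n\to D_{n-1}$ is a torsor under $\widetilde{\mathfrak u}_n/\overline\Lambda_n=X_{\Lambda_n}$. Induction gives (a).

Assume inductively that $D_{n-1}$ is a formal polydisc. The origin is a section of the torsor over the closed point. As $X_{\Lambda_n}$ is formally smooth, the lifts of a section across a square-zero thickening of affine schemes form a torsor under a quasi-coherent sheaf. So lifts exist, and in the limit $D_n\simeq D_{n-1}\times X_{\Lambda_n}$ as formal schemes. This proves (b) for split $\Gamma$.

For general $\Gamma$, take $\Gamma^0\subset\Gamma$ as in Lemma 3.2, and write $D^0=D(U,\Gamma^0)=\operatorname{Spf}R^0$. By Proposition 2.5, $\overline{\Gamma^0}$ is normal in $\overline\Gamma$. The group $\Delta=\overline\Gamma/\overline{\Gamma^0}$ acts freely on $D^0$, with quotient $D$.

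By descent along $\widetilde U\to D^0$, the map $\Delta\to D^0$ is a closed immersion. Modulo $\pi^m$, the affine scheme $\overline\Gamma$ maps into an Artinian subscheme of $D^0$, so $\Delta$ is finite modulo $\pi^m$. It is also flat, because $\overline\Gamma$ is flat and $\overline\Gamma\to\Delta$ is faithfully flat. Thus $\Delta$ is a connected finite flat group scheme over $O$.

Freeness says that $R^0\widehat\otimes R^0\to R^0\otimes\mathcal O(\Delta)$ is onto. The image of $R^0\otimes R^0$ is then a dense submodule of a finite $R^0$-module, so it is the whole module. Hence $\Delta$ acts freely on $\operatorname{Spec}R^0$. By [SGA3, V, Thm. 4.1], $\operatorname{Spec}R^0$ is a $\Delta$-torsor over $\operatorname{Spec}R$, where $R=(R^0)^\Delta$.

It follows that $R$ is a complete noetherian local ring and that $D=\operatorname{Spf}R$. By faithfully flat descent, $R$ is $O$-flat and $R/\pi R$ is regular. Its residue field is $k$, so $R\simeq O[[t_1,\dots,t_d]]$. ∎

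Let $O^\flat=\varprojlim_{x\mapsto x^p}O_C/p$, regarded as an adic $k$-algebra. By 2.2 (i) we have $\widetilde U(O^\flat)=\widetilde U(O_C)\supset U(\mathbf Q_p)$.

**3.4. Proposition.**

**(a)** *Over $C$, we have $D_\eta=\widetilde U_\eta/\Gamma$ as $v$-sheaves.*

**(b)** *The map $\widetilde U(O^\flat)\to D_k(O^\flat)$ is bijective.*

*Proof.* Let $S=\operatorname{Spa}(A,A^+)$ be strictly totally disconnected over $C$. A finite flat cover of $\operatorname{Spec}A^+$ that is étale over $A$ has a section, since finite étale covers of $S$ split and $A^+$ is integrally closed in $A$. Therefore the maps $\widetilde{\mathfrak u}_i(A^+)\to X_{\Lambda_i}(A^+)$ and $D^0(A^+)\to D(A^+)$ are onto. Induction along the tower of $D^0$ shows that $\widetilde U(A^+)\to D(A^+)$ is onto.

The fibres are the orbits of $\overline\Gamma(A^+)$. By 2.4, this is the group of continuous maps $|S|\to\Gamma$. This proves (a).

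Over $k$, multiplication by $p$ on a connected $p$-divisible group is finite, surjective, and radicial. So is $D^0_k\to D_k$. These maps are therefore bijective on $O^\flat$-points, and the same induction proves (b). ∎

**3.5. Linear subspaces.** The power-bounded functions on $D_\eta$ form the ring $R$. So a morphism between generic fibres of formal polydiscs extends uniquely to the formal schemes.

Let $H$ and $u$ be as in 1.6, and enlarge $F$ so that the point $u\Gamma$ is rational. By 3.4 (a), the orbit map through this point identifies $D(U,u\Gamma u^{-1})$ with $D(U,\Gamma)$. Composing with the map induced by $H\subset U$ gives the morphism of 1.6. The torsion points on it are $H(\mathbf Q_p)u\Gamma/\Gamma$.

To see that it is finite, we may assume $u=1$. Its fibre over the closed point is covered by the affine scheme $(\widetilde H\cap\overline\Gamma)_k$, and so it is Artinian.

## 4. Proof of Basic Theorem A

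**4.1. The period map.** We recall the following from [SW2, Lectures 22–24]. Let $\mathcal F$ be the variety over $\breve E$ of filtrations of type $\mu$, and put $d=\dim\mathcal F$. The infinite level space $\mathcal M_\infty$ is a $G(\mathbf Q_p)$-torsor over a non-empty open subspace $\mathcal F^a\subset\mathcal F$, and $\mathcal M_K=\mathcal M_\infty/K$.

At a classical point $x\in\mathcal F^a$, the filtered isocrystals $(W\otimes L,b\sigma,\operatorname{Fil}_x)$ are admissible for all representations $W$ of $G$. A point $y\in\mathcal M_\infty(C)$ above $x$ is a tensor isomorphism
$$W\simeq V_{\rm cris}(W\otimes L,b\sigma,\operatorname{Fil}_x).\tag{2}$$
The Galois action is $\tau(y)=y\rho_y(\tau)$.

Let $\mathfrak g=\operatorname{Lie}G$. Let $\mathfrak n$ and $\mathfrak m$ be the parts of $(\mathfrak g\otimes L,\operatorname{Ad}(b)\sigma)$ of negative slope and of slope zero, and put $N=\exp\mathfrak n$. The sheaf of groups
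$$\widetilde N=\exp\,(\mathfrak n\otimes B^+_{\rm cris})^{\varphi=1}$$
consists of automorphisms of the $G$-bundle attached to $b$ on the Fargues–Fontaine curve. It therefore acts on $\mathcal M_\infty$, commuting with $G(\mathbf Q_p)$. It acts on $\mathcal F$ through $\theta:\widetilde N\to N$.

**4.2. Lemma.** *The group $N$ has an open orbit $\Omega$ in $\mathcal F$, and $\mathcal F^a=\Omega$. For each classical point $x\in\Omega$, the subobject $\mathfrak n$ is admissible with jumps in $\{-1,0\}$. The orbit map $\widetilde N\to\Omega$ through $x$ is surjective, with stabilizer $\exp V_{\rm cris}(\mathfrak n)$.*

*Proof.* Let $x\in\mathcal F^a$ be classical. The sum of the positive roots pairs to $d$ with $\mu$, hence also with $\mu^\diamond$. As $b$ is $\mu$-ordinary, the Newton number of $\mathfrak n$ is $t_N(\mathfrak n)=-d$.

The filtration on $\mathfrak g$ has jumps in $\{-1,0,1\}$, and $\operatorname{Fil}^0$ has codimension $d$. So every subspace $\mathfrak a$ has Hodge number
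$$t_H(\mathfrak a)=\dim(\mathfrak a\cap\operatorname{Fil}^1)-\dim\mathfrak a/(\mathfrak a\cap\operatorname{Fil}^0)\ \ge\ -d.\tag{3}$$
Weak admissibility gives $t_H(\mathfrak n)\le t_N(\mathfrak n)$, so equality holds in (3) for $\mathfrak n$. Thus $\mathfrak n$ is admissible, $\mathfrak n\cap\operatorname{Fil}^1=0$, and $\mathfrak n+\operatorname{Fil}^0$ is the whole Lie algebra.

The last equality says that $Nx$ is open, so it is the unique open orbit $\Omega$. The set $\mathcal F^a\setminus\Omega$ is open in a closed subvariety and has no classical points. Hence it is empty.

Let $\mathfrak z$ be a graded piece of the lower central series of $\mathfrak n$. It is admissible, with jumps in $\{-1,0\}$ and negative slopes. So it comes from a connected $p$-divisible group. The logarithm of this group is étale and surjective, which gives an exact sequence of $v$-sheaves
$$0\to V_{\rm cris}(\mathfrak z)\to(\mathfrak z\otimes B^+_{\rm cris})^{\varphi=1}\to(\mathfrak z/\operatorname{Fil}^0)\otimes\mathbf G_a\to0.$$

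Now take for $\mathfrak z$ the last term of the series. Then $\Omega=N/\exp\operatorname{Fil}^0\mathfrak n$ is a torsor under $\mathfrak z/\operatorname{Fil}^0$ over the analogous space for $\mathfrak n/\mathfrak z$. Moreover $\widetilde N$ surjects onto the analogous group, because isocrystals over $k$ are semisimple. Induction shows that $\widetilde N\to\Omega$ is surjective.

The stabilizer of $x$ is the exponential of $\operatorname{Fil}^0(\mathfrak n\otimes B^+_{\rm cris})^{\varphi=1}=V_{\rm cris}(\mathfrak n)$. Finally, $\mathcal F^a$ is $\widetilde N$-stable, so it equals $\Omega$. ∎

**4.3. The homomorphism $r$.** Let $Z(\nu)$ be the centralizer of $\nu$. The parabolic subgroup $Z(\nu)N$ and the stabilizer of a point of $\Omega$ share a maximal torus. This torus is $N$-conjugate to a maximal torus of $Z(\nu)$. Hence $\nu$ fixes a point $x_0\in\Omega$.

As $\nu$ contracts $N$, this fixed point is unique. So $x_0$ is $\breve E$-rational and is fixed by $Z(\nu)$, and in particular by $J_b(\mathbf Q_p)$. Choose $y_0\in\mathcal M_\infty(C)$ above $x_0$, and put $\rho=\rho_{y_0}$.

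At $x_0$ the filtration is compatible with the slope grading. So $\mathfrak m$ is an admissible direct summand of slope zero contained in $\operatorname{Fil}^0$, and $V_{\rm cris}(\mathfrak m)$ is a trivial representation. By (2) it is a subalgebra of $\mathfrak g$, conjugate to $\mathfrak m$ over $\operatorname{Frac}B_{\rm cris}$. It is therefore the Lie algebra of a connected reductive subgroup $M\subset G$ of maximal rank.

The image of $\rho$ centralizes $M$, so it lies in the centre of $M$. Its Zariski closure is connected, because a crystalline representation of $\operatorname{Gal}_{\breve E}$ with finite image is trivial. This closure is thus a torus.

The Hodge–Tate cocharacter of $\rho$ is fixed by inertia. After an unramified extension of $E$ it is defined over $E$; let $r$ be its reflex norm. Both $\rho$ and $r\circ\chi$ are crystalline, with the same Hodge–Tate cocharacter. Their quotient is crystalline of weight zero, hence trivial. So $\rho=r\circ\chi$.

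It follows that under (2) the slope grading corresponds to $-(r\circ\delta)/[E:\mathbf Q_p]$. Thus $M$ is the centralizer of $r\circ\delta$, and $V_{\rm cris}(\mathfrak n)=\mathfrak u$. Taking automorphisms of both sides of (2) gives $J_b(\mathbf Q_p)\simeq M(\mathbf Q_p)$, where $j$ corresponds to $m$ if $jy_0=y_0m$.

Let $\prod\tau^{n_\tau}$ be a weight of $T_E$ on $\mathfrak u$. The exponent of the given embedding $E\subset C$ is a Hodge–Tate weight of $\mathfrak u$, so it is $0$ or $1$. The set of weights is stable under $\operatorname{Gal}_{\mathbf Q_p}$, so every $n_\tau$ is $0$ or $1$. Their sum is positive. Hence $\mathfrak u$ is formal, and $\widetilde N=\widetilde U_\eta$ by 2.2 (ii).

**4.4. Proof of 1.3 (a).** The stabilizer of $x_0$ in $\widetilde U_\eta$ is $U(\mathbf Q_p)$. By (2), its elements satisfy $uy_0=y_0u$. By Lemma 4.2, the map $(n,g)\mapsto ny_0g$ is a morphism of $G(\mathbf Q_p)$-torsors over $\Omega_C$, and so an isomorphism
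$$\widetilde U_{\eta,C}\times^{U(\mathbf Q_p)}G(\mathbf Q_p)\simeq\mathcal M_{\infty,C}.\tag{4}$$
Dividing by $K$ gives $\mathcal M_{K,C}=\coprod_g\widetilde U_{\eta,C}/\Gamma_g$.

As $MU$ is parabolic, the set $(MU)(\mathbf Q_p)\backslash G(\mathbf Q_p)/K$ has finitely many representatives $g_i$. Define the finite abelian extension $F$ by $\operatorname{Gal}_F=\rho^{-1}(\bigcap_i g_iKg_i^{-1})$. Choose each $g$ of the form $mg_i$ with $m\in M(\mathbf Q_p)$. Since $\rho$ is central in $M$, we get
$$\rho(\operatorname{Gal}_F)\subset gKg^{-1}.\tag{5}$$

Whenever (5) holds, $\Gamma_g$ is stable and the point $y_0gK$ is $F$-rational. Its orbit map $\widetilde U_\eta\to\mathcal M_{K,F}$ is then defined over $F$. By Proposition 3.4 (a), this map identifies $D(U,\Gamma_g)_\eta$ with a component, since this can be checked over $C$. Smooth rigid spaces over $F$ embed fully faithfully into $v$-sheaves over $F$ [SW2, Prop. 10.2.3]. ∎

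**4.5. Proof of 1.3 (b).** By (4), the torsion points are the points above $x_0$. Their representations are conjugate to restrictions of $\rho$, so they have values in tori.

Conversely, let $y$ lie above $x$, and suppose that $\rho_y$ has values in a torus after a finite extension. Then the admissible filtered isocrystal $\mathfrak g\otimes L$ is semisimple. Let $h\in\mathfrak m^{\varphi=1}$ be the derivative of $\nu$. We have $t_N(\mathfrak n+Lh)=-d$, so $\mathfrak n+Lh$ is admissible by (3).

By semisimplicity, $\mathfrak n$ has an admissible complement in $\mathfrak n+Lh$. For slope reasons this complement is $Lh$. Hence $h\in\operatorname{Fil}^0_x$. So $\nu$ fixes $x$, and $x=x_0$. ∎

**4.6. Proof of 1.3 (c): canonical lifts.** Write $K$ as the stabilizer of a point $z$ of the Bruhat–Tits building inside the kernel of the Kottwitz homomorphism $\kappa$. Let $\mathcal B_M$ be the union of the apartments of the maximal split tori of $M$.

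Each $U(\mathbf Q_p)$-orbit in the building meets $\mathcal B_M$ exactly once. Indeed, let $S\subset M$ be a maximal split torus, and let $U'\supset U$ be the unipotent radical of a minimal parabolic subgroup containing $S$. By the Iwasawa decomposition, the apartment of $S$ is a fundamental domain for $U'(\mathbf Q_p)$. Existence follows from $U'=U(U'\cap M)$. Uniqueness follows because any two points of $\mathcal B_M$ lie in one such apartment.

As $U(\mathbf Q_p)\subset\ker\kappa$, each $U(\mathbf Q_p)$-orbit in $G(\mathbf Q_p)/K$ contains exactly one coset $gK$ with $gz\in\mathcal B_M$. We call the corresponding points $y_0gK$ the *canonical lifts*. They do not depend on $y_0$, or on $z$ within its facet. They are permuted by $J_b(\mathbf Q_p)$, since $M(\mathbf Q_p)$ preserves $\mathcal B_M$.

The group $r(O_E^\times)$ is compact and central in $M$, so it fixes $\mathcal B_M$ pointwise. It lies in $\ker\kappa$ by the functoriality of $\kappa$. So (5) holds with $F=\breve E$.

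**4.7. Proof of 1.3 (c): the tower.** By Theorem 3.3 (a), it suffices to show that $\Gamma=\Gamma_g$ is split. Choose a maximal split torus $S\subset M$ whose apartment contains $gz$. By [BT, I, §§6.4, 7.1], $\Gamma$ is the product of the groups $\Gamma_a=\Gamma\cap U_a$, where $a$ runs through the non-divisible roots of $S$ in $\mathfrak u$. Each root group $U_a=\exp(\mathfrak g_a\oplus\mathfrak g_{2a})$ is $T_E$-stable.

We will construct an equivariant polynomial section $\mathfrak g_a\to U_a$ that maps the image of $\Gamma_a$ into $\Gamma_a$. Products of these sections, and of the maps $\exp$ on the spaces $\mathfrak g_{2a}$, then give the $s_i$. If $\mathfrak g_{2a}=0$, take $\exp$.

Otherwise choose a finite unramified extension $Q/\mathbf Q_p$ over which $G$ is quasi-split, and a maximal $Q$-split torus $S'\supset S$ whose apartment contains $gz$. The centralizer $T'$ of $S'$ is a maximal torus of $M_Q$, so it contains the image of $r$. Let $\Gamma'_a$ be the stabilizer of $gz$ in $U_a(Q)$. It is the product of its intersections with the root groups of $S'$.

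By [BT, II, §4], each of these root groups is either a vector group or a Weil restriction of
$$\{(x,y):y+\bar y=x\bar x\}$$
for a quadratic extension of fields. In the second case the intersection is defined by a lower bound on $\operatorname{val}y$, and $T'$ acts by maps $(x,y)\mapsto(\alpha x,\alpha\bar\alpha y)$.

Let $\omega$ have maximal valuation among the elements of trace one. For a point $(x,y)$ with $x\ne0$, the element $y/x\bar x$ has trace one, so $\operatorname{val}(\omega x\bar x)\ge\operatorname{val}y$. Thus $x\mapsto(x,\omega x\bar x)$ is an equivariant section with the required integrality.

The product of the sections for the roots of $S'$ above $a$ is an equivariant section $v\mapsto\exp(v+q'(v))$ over $Q$, with $q'$ quadratic. It maps the image of $\Gamma'_a$ into $\Gamma'_a$.

Choose $e\in O_Q$ of trace one, and put $q(v)=\operatorname{Tr}_{Q/\mathbf Q_p}(e\,q'(v))$ for $v\in\mathfrak g_a$. Suppose that $\exp(v+w)\in\Gamma_a$ with $w\in\mathfrak g_{2a}$. Then $q'(v)-w$ lies in $\log\Gamma_a'\cap(\mathfrak g_{2a}\otimes Q)$, which is an $O_Q$-lattice preserved by $\operatorname{Gal}(Q/\mathbf Q_p)$. So does
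$$q(v)-w=\operatorname{Tr}_{Q/\mathbf Q_p}\bigl(e(q'(v)-w)\bigr).$$
Hence $\exp(v+q(v))\in\Gamma'_a\cap U_a(\mathbf Q_p)=\Gamma_a$. This is the required section. ∎

## 5. Proof of Basic Theorem B

**5.1. Tubes.** We use the following properties of canonical models [PR, §§3.3, 4.2]. The scheme $\mathcal S$ is normal and flat. For the class $b$ attached to $x$, there is a continuous specialization map from $\mathcal M_{K_0}$ to the affine Deligne–Lusztig variety $X(b,\mu)_{K_0}$. The tube of $x$ is isomorphic to the interior of the fibre over a closed point. This isomorphism respects the shtukas, and hence the pro-étale $K_0$-torsors.

The variety $X(b,\mu)_{K_0}$ is the image of the union of the Iwahori level varieties $X_w(b)$, where $w$ is $\mu$-admissible [He2, Thm. 1.1]. These elements have length $\ell(w)\le d$. By [He1, Thm. 2.23], $\dim X_w(b)$ is at most $\ell(w)$ minus the pairing of the dominant Newton point with the sum of the positive roots. This pairing is $d$ here. So $X(b,\mu)_{K_0}$ is discrete, and the tube of $x$ is open and closed in $\mathcal M_{K_0}$.

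**5.2. Proof of (a) and (b).** Let $x'\in\mathcal S'(k)$ lie above $x$. As $\mathcal S'\to\mathcal S$ is finite, the tube of $x'$ is open and closed in $\mathcal M_{K,F}$.

By excellence, the complete local ring at $x'$ is a normal domain, flat over $O_F$. By [dJ, Thm. 7.4.1] it is the ring of functions bounded by $1$ on the tube. In particular the tube is connected, so it is some $D(U,\Gamma_g)_\eta$. Taking functions bounded by $1$ gives (b). The case $K=K_0$, $F=\breve E$ gives (a). ∎

**5.3. Proof of (c).** If the abelian variety $A_y$ has complex multiplication, then $\rho_y$ maps an open subgroup into a torus. So $y$ is torsion by 1.3 (b).

For the converse we follow the argument used for canonical lifts in [KZ]. Let $y$ be torsion. Let $I$ be the $\mathbf Q$-group of self-quasi-isogenies of the reduction of $A_y$ that fix the crystalline and $\ell$-adic realizations of the Hodge cycles defining $\mathbf G$. By [KMS, Thm. 6], $I^\circ$ is reductive and has the same rank as $\mathbf G$.

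The group $I(\mathbf Q)\subset J_b(\mathbf Q_p)$ fixes $x_0$, which is the Hodge filtration of $A_y$. So it lifts to quasi-isogenies of $A_y$ [BO, Thm. 3.15], and these fix the Hodge cycles. A maximal torus of $I$ thus gives a maximal torus of $\mathbf G$ that commutes with the Mumford–Tate group of $A_y$. The latter is therefore a torus. ∎

## 6. Rigidity, formal Lie groups, and torsion points

**6.1. The rigidity theorem.** Let $\mathfrak a^+$ be the Dieudonné module of a product of connected isoclinic $p$-divisible groups over $k$. Suppose that it has a Frobenius-compatible Lie bracket for which the Campbell–Hausdorff law is integral. Let $Z(\mathfrak a^+)$ be the quotient, for this law, of the universal cover by the Tate module scheme. Let an algebraic group $P$ over $\mathbf Q_p$ act on $\mathfrak a=\mathfrak a^+[1/p]$, preserving bracket and Frobenius, with no trivial subquotient.

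**Theorem** ([CO]; [DvH, Thm. 6.1.1, "Rigidity"]). *Let $Y\subset Z(\mathfrak a^+)$ be an integral closed formal subscheme. If $Y$ is stable under a compact open subgroup of $P(\mathbf Q_p)$ preserving $\mathfrak a^+$, then $Y=Z(\mathfrak h\cap\mathfrak a^+)$ for a Frobenius-stable Lie subalgebra $\mathfrak h\subset\mathfrak a$.*

**6.2. Corollary.** *Let $Y\subset D(U,\Gamma)_k$ be an integral closed formal subscheme, stable under an open subgroup of $\delta(\mathbf Z_p^\times)$. There is a unique Frobenius-stable Lie subalgebra $\mathfrak h\subset\mathbf D(\mathfrak u)$ such that, under 3.4 (b),*
$$Y(O^\flat)=\exp\,(\mathfrak h\otimes B^+_{\rm cris})^{\varphi=1}.$$
*In particular, $Y(O^\flat)$ is a subgroup of $\widetilde U(O^\flat)$.*

*Proof.* Take $\Gamma^0=\exp(p^m\Lambda)$ as in Lemma 3.2, with $m$ large. By construction $D^0_k=Z(\mathfrak a^+)$, where $\mathfrak a^+$ is the Dieudonné module of $X_{p^m\Lambda}$. The map $\operatorname{Spec}R^0/\pi\to\operatorname{Spec}R/\pi$ is a homeomorphism. Apply 6.1 to the reduced inverse image of $Y$, with $P=\mathbf G_m$ acting through $\delta$.

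Uniqueness holds because $\mathfrak h\mapsto(\mathfrak h\otimes B^+_{\rm cris})^{\varphi=1}$ is exact and faithful on isocrystals with negative slopes. ∎

**6.3. Proof of Basic Theorem C.** If $U$ is commutative then $D=X_\Gamma$, so (i) implies (ii). Reduction modulo $\pi$ shows that (ii) implies (iii).

Let $*$ be a multiplication as in (iii). Its unit is the only $k$-point, the origin. Its graph is an integral closed formal subscheme of $D_k^3=D(U^3,\Gamma^3)_k$, to which Corollary 6.2 applies. Thus $*:\widetilde U(O^\flat)^2\to\widetilde U(O^\flat)$ is a homomorphism.

We have $(x,y)=(x,1)(1,y)=(1,y)(x,1)$, and therefore $x*y=xy=yx$. So $\widetilde U(O^\flat)$ is commutative. It contains $U(\mathbf Q_p)$, which proves (i). ∎

**6.4. Proof of Basic Theorem D (a).** Dividing by a power of $\pi$, we may assume $\|f\|=1$. Suppose that the assertion fails. Then there is an ultrafilter $\mathcal U$ on the set of torsion points that contains $\{y:|f(y)|\le c\}$ and the complement of every proper linear subspace. Put
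$$\mathfrak p=\{a\in R:\ \lim\nolimits_{\mathcal U}|a(y)|<1\}.$$
This is a prime ideal containing $\pi$ and $f$. So $Y=\operatorname{Spf}R/\mathfrak p$ is an integral closed formal subscheme of $D_k$, different from $D_k$.

For $\tau\in\operatorname{Gal}_F$, the element $\chi(\tau)$ is an automorphism of the pair $(U,\Gamma)$, hence an $O$-automorphism of $D$. On torsion points it agrees with $\tau$. As $|a(\tau y)|=|a(y)|$ for all $a\in R$, it preserves $\mathfrak p$. Thus $Y$ is stable under the open subgroup $\chi(\operatorname{Gal}_F)$ of $O_E^\times$.

Let $\mathfrak h\subset\mathfrak n:=\mathbf D(\mathfrak u)$ be given by Corollary 6.2. By uniqueness it is preserved by $\chi(\operatorname{Gal}_F)$. The $O^\flat$-points are Zariski dense in every reduced closed formal subscheme of $D_k$, since formal curves are. Hence $\mathfrak h\ne\mathfrak n$. As $\mathfrak n$ is nilpotent,
$$\mathfrak w=\mathfrak n/(\mathfrak h+[\mathfrak n,\mathfrak n])\ne0.$$

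We claim that $\mathfrak w=\mathbf D(W)$ for a $T_E$-equivariant quotient $W$ of $\mathfrak u/[\mathfrak u,\mathfrak u]$. The $\mathbf Q_p$-algebra generated by $\chi(\operatorname{Gal}_F)$ in $\operatorname{End}\mathfrak u$ is a product of fields $E_j$. So $\mathfrak u/[\mathfrak u,\mathfrak u]=\bigoplus W_j^{m_j}$ with $\dim_{E_j}W_j=1$. Each $\mathbf D(W_j)$ is free of rank one over $E_j\otimes L$. It is therefore simple as an isocrystal with $E_j$-action, and its endomorphism ring is $E_j$. So the $E_j$-linear quotients of $W_j^{m_j}$ and of $\mathbf D(W_j)^{m_j}$ correspond to each other. This proves the claim.

Let $\Lambda\subset W$ be the image of $\Gamma$. The morphism $D\to X_\Lambda$ sends $Y(O^\flat)$, and hence $Y$, to the origin. So the coordinates of $X_\Lambda$ pull back into $\mathfrak p$.

Consequently, on some set in $\mathcal U$, the images of the points $y$ lie in a closed polydisc of radius less than $1$ in $X_\Lambda$. This polydisc contains only finitely many torsion points, because a fixed power of $p$ maps it into a region where the logarithm is injective. Hence the image of $y$ is constant on a set in $\mathcal U$.

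The torsion points with a given image form a set $H(\mathbf Q_p)u\Gamma/\Gamma$, where $H=\ker(U\to W)\ne U$. They lie on a proper linear subspace, contrary to the choice of $\mathcal U$. ∎

**6.5. Proof of Basic Theorem D (b) and (c).** We prove (b) by induction on $\dim U$. If all $f_i$ vanish, take $D$ itself. If some $f_i\ne0$, then by (a) we have $|f_i(y)|>\|f_i\|/2$ outside finitely many proper linear subspaces. Each of these is the space of a Serre–Tate pair of smaller dimension, and its linear subspaces are linear in $D$. Apply the inductive hypothesis to each of them, and take the least of the constants.

For (c), apply (b) to generators of the ideal of the closed subset. Its torsion points lie on finitely many linear subspaces contained in it. Their images are closed by 3.5. By density and irreducibility, one of them is the whole subset. ∎

## 7. Proof of Theorem 1.7

**7.1. Reduction to a Levi subgroup.** Assume that $G$ is quasi-split and that $b$ is not $\mu$-ordinary. Take $\nu$ and $\mu$ dominant. Let $I_1\neq\emptyset$ be the set of simple roots whose coroots occur in $\mu^\diamond-\nu$. Let $I_2$ be the union of $I_1$ with the simple roots orthogonal to $\nu$. Let $H_1\subset H_2$ be the corresponding standard Levi subgroups.

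By [Ko, I, 6.2] we may assume that $b\in H_2(L)$, with Newton point $\nu$. The class $\kappa_{H_2}(b)-\mu$ in $\pi_1(H_2)_{\rm Gal}$ is torsion. It lies in the kernel of the map to $\pi_1(G)_{\rm Gal}$, and this kernel is torsion free. So $b\in B(H_2,\mu)$.

For $\alpha\in I_2\setminus I_1$ we have
$$0\le\langle\alpha,\mu^\diamond\rangle=\langle\alpha,\mu^\diamond-\nu\rangle\le0.$$
So $\alpha$ is orthogonal to $\mu$ and to $I_1$. Hence $H_2^{\rm ad}$ is the product of $H_1^{\rm ad}$ and a group on which $\mu$ is trivial. The set $B(\cdot,\mu)$ depends only on the adjoint group [Ko, II, 6.5], so $B(H_1,\mu)=B(H_2,\mu)$. We may thus assume $b\in B(H_1,\mu)$. Every simple coroot of $H_1$ occurs in $\mu^\diamond-\nu$; that is, this datum is Hodge–Newton irreducible.

**7.2. A cover of degree prime to $p$.** For a quasi-split Hodge–Newton irreducible datum, the simply connected cover of the derived group acts trivially on the set of geometric components at infinite level [GLX, Thm. 1.14]. By functoriality, the image of $H_1^{\rm sc}(\mathbf Q_p)$ stabilizes a component of $\mathcal M_{\infty,C}$.

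As $H_1^{\rm sc}$ is quasi-split and non-trivial, it receives a non-trivial homomorphism from $\mathrm{SL}_2$. The group $\mathrm{SL}_2(\mathbf Z)$ has non-central elements of orders $3$ and $4$. So the image of $H_1^{\rm sc}(\mathbf Q_p)$ in $G(\mathbf Q_p)$ contains an element $s$ of prime order $\ell\ne p$.

Let $K'$ be an open pro-$p$ subgroup normalized by $s$, and put $K=K'\langle s\rangle$. Then $\mathcal M_{K',C}\to\mathcal M_{K,C}$ is an étale $\langle s\rangle$-torsor, and $s$ stabilizes a component of its source. So some component of $\mathcal M_{K,C}$ has a connected cyclic étale cover of degree $\ell$.

An open polydisc over $C$ has no such cover. Indeed, it is an increasing union of closed polydiscs, on which every line bundle is trivial and every unit is an $\ell$-th power. This proves Theorem 1.7. ∎
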